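\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Mct}{\mathfrak M^{ct}}
\newcommand{\Mbar}{\overline{\mathfrak M}}
\newcommand{\Sm}{\mathfrak S^{1/r,\mathbf m}_{g,n}}
\newcommand{\Smbar}{\overline{\mathfrak S}^{1/r,\mathbf m}_{g,n}}
\newcommand{\SK}{\mathfrak S^{1/r}_{g,n}(\mathcal K)}
\newcommand{\SKbar}{\overline{\mathfrak S}^{1/r}_{g,n}(\mathcal K)}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\co}{\mathcal O}
\newcommand{\ch}{\mathcal H}
\newcommand{\ck}{\mathcal K}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{nb}[theorem]{Note}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\begin{document}

\title[The $p$-rank strata of spin curve moduli]{Irreducibility of the
$p$-rank strata of the moduli of higher spin curves}
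\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jarvis counted the irreducible components of the moduli of $r$-spin
curves in every characteristic $p$ prime to $r$. This article shows
that his count remains correct when the $p$-rank $f$ of the curve is
prescribed. For all $g$, $n$ and $0\le f\le g$, the spin curves of
$p$-rank $f$ in any one component form an irreducible locus. The only
exceptions are the supersingular cases $(g,f)=(1,0)$ and $(2,0)$, where
the statement is false in general. The same holds for the $r$th roots
of any line bundle on the universal curve.

The case $r=1$ says that every $p$-rank stratum of the moduli of curves
of genus $g\ge3$ is irreducible. This answers a question of Achter and
Pries.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the stack $\Sm$ of smooth $n$-pointed curves of
genus $g$ with an $r$th root of $\omega(-\sum m_ip_i)$, and the smooth
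compactification $\Smbar$ constructed by Jarvis \cite{jarvis}. We
assume that $r$ divides $2g-2-\sum m_i$. Let $d_{g,r}(\mathbf m)$ be
the number of positive divisors of
\[
1\quad(g=0),\qquad \gcd(r,m_1,\dots,m_n)\quad(g=1),\qquad
\gcd(2,r,m_1,\dots,m_n)\quad(g\ge2).
\]
Jarvis proved that, over an algebraically closed field of
characteristic prime to $r$, these stacks have exactly
$d_{g,r}(\mathbf m)$ irreducible components, and that the components
are disjoint \cite[\S3.3]{jarvis}.

In characteristic $p>0$ the stacks are stratified by the $p$-rank $f$
of the Jacobian. The stratum of $p$-rank $f$ has codimension $g-f$
\cite{fvdg}, so Jarvis's theorem is a statement about the open stratum
$f=g$. Our main result, Theorem~\ref{main}, extends it to all the
strata:
\begin{quote}
\emph{Unless $(g,f)$ is $(1,0)$ or $(2,0)$, the locus of $p$-rank $f$
in $\Sm$, and in $\Smbar$, has exactly $d_{g,r}(\mathbf m)$ irreducible
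components, one in each component of the whole stack.}
\end{quote}
The two exceptions cannot be removed (Note~\ref{sharp}).

The closest earlier work is that of Achter and Pries \cite{ap}.
Building on Faber and van der Geer \cite{fvdg}, they described how a
component of a $p$-rank stratum of $\mathfrak M_g$ meets the boundary,
and they computed its $\ell$-adic monodromy. They asked how many
components there are \cite[Question 3.8]{ap}, and recorded that the
answer was known for $f=g$ and for $g\le3$. The low-genus cases come
from abelian varieties, whose $p$-rank strata are irreducible, with the
same two exceptions, by work of Chai, Oort, Ekedahl and van der Geer
\cite{chai,chai-oort,evdg}. The case $r=1$ of our theorem answers the
question in every genus. To our knowledge that case is new as well.

\subsection{Overview and Outline of the Paper}

\subsubsection{Local Structure}
The main difficulty is $p$-rank zero. Each component of that stratum
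contains curves $C'\cup E$ with a supersingular elliptic tail $E$, but
the stratum is singular at such curves, and several components might
pass through them. In Section~\ref{tail} we write down local equations.
They show that near a general such curve the stratum has one branch if
$g$ is odd and $p+1$ branches if $g$ is even.

In the even case the branches are indexed by the $(p+1)$st roots of a
Hasse invariant $\eta$ of $C'$, so we must show that monodromy permutes
these roots transitively. This is done in Section~\ref{ram}. We attach
a tail at a \emph{zero} of the differential killed by the Cartier
operator, and find nearby a family of smooth curves along which the
roots of $\eta$ ramify.

The use of Hasse--Witt matrices for such local questions goes back to
Koblitz \cite{koblitz}, and the $p+1$ branches in genus two are
classical (see \cite{koblitz,katsura-oort}). The invariant $\eta$ is a
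case of the generalized Hasse invariants of Ekedahl and Oort
\cite{oort}.

\subsubsection{Geometry}
In Section~\ref{geometry} we observe that roots of a line bundle define
a finite \'etale cover of the stack of curves of compact type, and we
prove the theorem for all such covers by induction on $g$. The results
on abelian varieties are used only for $g\le3$. The inductive step
combines the local analysis with a degeneration to a curve with two
elliptic tails, a device we take from \cite{ekedahl,ap}.

\subsection{Conventions and Notation}

Throughout, $p$ is a prime not dividing $r$, and $2g-2+n>0$. We work
over $k=\overline{\mathbb F}_p$; the results then hold over every
algebraically closed field of characteristic $p$. We fix an embedding
in $\mathbb C$ of the ring $W$ of Witt vectors of $k$. The stack of
stable $n$-pointed curves of compact type is $\Mct_{g,n}$. If a stack
$Y$ carries a family of stable curves, then $Y^f$ denotes the reduced,
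locally closed substack of $Y_k$ where the $p$-rank is exactly $f$.

We write $F$ for the $p$-linear Frobenius operator on $H^1(C,\co_C)$.
The $p$-rank of $C$ is the rank of a high power of $F$, and the
\emph{$a$-number} is the corank of $F$. The curve obtained by gluing a
point $P$ of $C'$ to the origin $O$ of an elliptic curve $E$ is
$C'\cup_PE$. We do not keep track of signs, since every element of $k$
has roots of all orders.

\section{Local Structure of the Strata}

\subsection{Background on Frobenius and Deformations}

We begin with two known results.

\begin{fact}[{\cite[Theorem 2.3, Lemma 2.5]{fvdg};
\cite[Lemma 3.2, Proposition 3.4]{ap}}]\label{pure}
Let $g\ge1$ and $0\le f\le g$.
\begin{enumerate}
\item The stratum $\Mbar_{g,n}^f$ is non-empty, of pure dimension
$2g-3+n+f$, and smooth curves are dense in it.
\item If $g\ge2$, every irreducible component of $(\Mct_g)^f$ contains
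a curve $C'\cup_PE$ in which the elliptic curve $E$ has $p$-rank
$\min(f,1)$.
\end{enumerate}
\end{fact}

Let $K$ be a field containing $k$, and let $C_0$ be a stable curve of
compact type over $K$, of genus $g\ge2$ and $p$-rank $f$. Let $C$ be
its universal deformation over $A\cong K[[t_1,\dots,t_{3g-3}]]$. We
write $V\subset\spec A$ for the reduced closed subscheme where the
$p$-rank is $f$. The morphism $\spec A\to\Mct_{g,k}$ is flat, so $V$
has pure codimension $g-f$.

The Jacobian of $C$ is a principally polarized abelian scheme. Its
first de Rham cohomology $\ch$ lies in an exact sequence
\[
0\to\Lambda\to\ch\to H\to0,\qquad
\Lambda=H^0(C,\omega),\quad H=H^1(C,\co).
\]
It carries the Gauss--Manin connection
$\nabla:\ch\to\ch\otimes\Omega_A$, where $\Omega_A$ is the module of
continuous differentials over $K$. It also carries a horizontal
symplectic form $\langle\ ,\ \rangle$, for which $\Lambda$ is
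Lagrangian and dual to $H$. We use the following standard properties
(see \cite[\S2]{katz} and \cite{oort-steenbrink}).
\begin{enumerate}
\item[(a)] Frobenius induces a $p$-linear map $\Phi:H\to\ch$ lifting
$F$. It takes a basis of $H$ to a basis of a Lagrangian direct summand,
and $\nabla\Phi v=0$ for all $v\in H$.
\item[(b)] The Kodaira--Spencer map identifies
$H^0(C,\omega^{\otimes2})$ with the differentials on $\spec A$ having
logarithmic poles on the boundary. At a node $w_1w_2=t$, the residue
along $t=0$ is, up to sign, the coefficient of $(dw_1/w_1)^2$ at the
node.
\item[(c)] Under this identification
$\langle\alpha,\nabla\beta\rangle=\pm\alpha\beta$ for
$\alpha,\beta\in\Lambda$. This holds over the locus of smooth curves,
and hence everywhere.
\end{enumerate}
Suppose that $I\subset A$ is an ideal and $Fv\in IH$. Then $\Phi v$ is
congruent modulo $I$ to some $\alpha\in\Lambda$, and for every
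$\beta\in\Lambda$ we obtain
\begin{equation}\label{deriv}
d\langle Fv,\beta\rangle=\langle\Phi v,\nabla\beta\rangle
\equiv\pm\alpha\beta\pmod{I\Omega_A}.
\end{equation}

\begin{lemma}\label{smooth}
Let $C'$ be a smooth curve of $a$-number at most one. If $C_0=C'$, or
if $C_0=C'\cup_PE$ with $E$ ordinary, then $(\Mct_g)^f$ is smooth at
$C_0$ and $V$ is irreducible.
\end{lemma}

\begin{proof}
We may assume that $K$ is algebraically closed and that $c=g-f$ is
positive. The space $H^1(C_0,\co)$ has a basis consisting of $f$
vectors fixed by $F$ and of vectors $e,Fe,\dots,F^{c-1}e$ with
$F^ce=0$. Each fixed vector has a fixed lift to $H$, namely the limit
of the iterates of any lift. Lift $e$ to $e_1$ and put
$e_{i+1}=Fe_i$. This gives a basis of $H$. Let
$\omega_1,\dots,\omega_c$ be the members of the dual basis
corresponding to $e_1,\dots,e_c$.

A point lies in $V$ exactly when $F$ is nilpotent on the quotient of
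$H$ by the fixed vectors, that is, when the $c$ functions
$\langle Fe_c,\omega_i\rangle$ vanish. By \eqref{deriv}, their
differentials at the closed point are $\pm\alpha\omega_i$, where
$\alpha=\Phi e_c\ne0$. At that point $\alpha$ and the $\omega_i$ are
forms on the integral curve $C'$, so these products are linearly
independent.
\end{proof}

\subsection{Regular Nilpotent Curves}

\begin{defn}
A smooth curve $X$ of genus $g\ge1$ over $K$ is \emph{regular
nilpotent} if it has $p$-rank zero and $a$-number one. Equivalently,
there is an $e\in H^1(X,\co)$, called a \emph{generator}, such that
$e,Fe,\dots,F^{g-1}e$ is a basis and $F^ge=0$. We denote the dual basis
of $H^0(X,\omega)$ by $\omega_1^X,\dots,\omega_g^X$.
\end{defn}

By (a), the class $\Phi(F^{g-1}e)$ is a non-zero regular differential,
orthogonal to the image of $F$. Hence
\[
\Phi(F^{g-1}e)=\eta(X,e)\,\omega_1^X
\]
for some $\eta(X,e)\in K^\times$, which we call the \emph{Hasse
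invariant}. Any other generator has the form
$e'=ce+\sum_{i\ge1}c_iF^ie$, and then
$\eta(X,e')=c^{p^g+1}\eta(X,e)$. In particular, \emph{when $g$ is odd,
the class of $\eta(X,e)$ modulo $(p+1)$st powers does not depend on
$e$.}

\subsection{Smoothing a Supersingular Tail}\label{tail}

\subsubsection{Local Coordinates}
Let $C'$ be a regular nilpotent curve of genus $h\ge1$ over $K$, let
$P\in C'(K)$, and let $E$ be a supersingular elliptic curve over $k$.
We take $C_0=C'\cup_PE$, so $g=h+1$. Let $w_1w_2=t$ be the equation of
$C$ at the node, with $w_1$ a coordinate on $C'$ and $w_2$ a coordinate
on $E$.

Modulo $t$, each of $\ch$, $\Lambda$ and $H$ is the sum of a $C'$-part
and an $E$-part. The two parts are orthogonal and respected by $\Phi$.
We say that an element has \emph{type $C'$} or \emph{type $E$} if its
reduction modulo $t$ lies in the corresponding part.

Choose $e_1\in H$ of type $C'$ lifting a generator for $C'$. Choose
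$e_0\in H$ of type $E$ lifting a generator for $E$ that is defined over
$k$. Put $e_{i+1}=Fe_i$ for $1\le i<h$. Then $e_0,\dots,e_h$ is a basis
of $H$. In the dual basis $\omega_0,\dots,\omega_h$, the form
$\omega_0$ has type $E$ and the others have type $C'$. We can write
\[
Fe_h=\sum_{i=1}^ha_ie_i+xe_0,\qquad
Fe_0=\sum_{i=1}^hy_ie_i+ue_0,\qquad x=t\xi,\quad y_i=t\zeta_i,
\]
with $a_i,u,\xi,\zeta_i\in A$. Put $I=(a_1,\dots,a_h,u,t)$. For
$i\ge1$, let $\omega_i(P)\in A/(t)$ be the value of $\omega_i/dw_1$ at
$P$. Define the unit $\omega_0(O)$ in the same way, using $w_2$.

\begin{lemma}\label{coords}\ 
\begin{enumerate}
\item The elements $a_1,\dots,a_h,u,t$ are part of a regular system of
parameters of $A$, and $V\cap\{t=0\}=\spec A/I$ as sets.
\item There are units $\eta',\eta''$ of $A/I$, with residues
$\eta(C',e_1)$ and $\eta(E,e_0)$, such that
\[
\xi\equiv\pm\eta'\,\omega_1(P)\,\omega_0(O),\qquad
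\zeta_i\equiv\pm\eta''\,\omega_i(P)\,\omega_0(O)\pmod I.
\]
\item We have $y_1=bx+t(b_1a_1+b_0u)$ for some $b\in A^\times$ and
$b_0,b_1\in A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Modulo $I$, the classes $\Phi e_h$ and $\Phi e_0$ are differentials in
the $C'$-part and the $E$-part, and the first is orthogonal to
$e_2,\dots,e_h$. So $\Phi e_h\equiv\eta'\omega_1$ and
$\Phi e_0\equiv\eta''\omega_0$, where $\eta',\eta''$ have the stated
residues. By \eqref{deriv}, modulo $I\Omega_A$,
\[
da_i\equiv\pm\eta'\omega_1\omega_i,\quad
du\equiv\pm\eta''\omega_0^2,\quad
dx\equiv\pm\eta'\omega_1\omega_0,\quad
dy_i\equiv\pm\eta''\omega_i\omega_0.
\]
The cotangent space of $\{t=0\}$ is
$H^0(C',\omega^{\otimes2}(P))\oplus H^0(E,\omega^{\otimes2}(O))$, and
the $da_i$ and $du$ are independent in it. Where $t=0$, the operator
$F$ is nilpotent exactly when $F^he_1=Fe_0=0$. This proves (1).

For (2) we use an algebraic form of the first-order expansion of
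periods in \cite[Chapter III]{fay}. Near the node, for $i\ge1$,
\begin{equation}\label{node}
\omega_i=(w_1\varphi_i+t\psi_i)\frac{dw_1}{w_1},\qquad
\omega_0=(w_2\varphi_0+t\psi_0)\frac{dw_1}{w_1},
\end{equation}
where $\varphi_i$ and $\varphi_0$ take the values $\omega_i(P)$ and
$-\omega_0(O)$ at the node. The product $\omega_i\omega_0$ vanishes on
both components over $t=0$, so it is divisible by $t$. By \eqref{node}
and (b), the quotient has residue $\pm\omega_i(P)\omega_0(O)$ along
$t=0$. Therefore
\[
\omega_i\omega_0\equiv\pm\omega_i(P)\,\omega_0(O)\,dt\pmod{t\Omega_A}.
\]
Since $dx\equiv\xi\,dt$ and $dy_i\equiv\zeta_i\,dt$ modulo $t$, part
(2) follows.

For (3), choose lifts $\tilde e_i\in\ch$ of the $e_i$ having the same
types, with $\tilde e_i=\Phi e_{i-1}$ for $i\ge2$. Write
\[
\Phi e_h=\sum_{i=1}^ha_i\tilde e_i+x\tilde e_0+\sum_{j=0}^hc_j\omega_j.
\]
Here $c_1$ is a unit and $c_0\in(t)$. The image of $\Phi$ is isotropic.
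Pairing with $\tilde e_j$ therefore gives $c_j\in(a_1,x)$ for $j\ge2$,
and pairing with $\Phi e_0$ gives
\[
a_1\langle\tilde e_1,\Phi e_0\rangle+x\langle\tilde e_0,\Phi e_0\rangle
=\pm\Big(c_0u+\sum_{j=1}^hc_jy_j\Big).
\]
Now $\langle\tilde e_1,\Phi e_0\rangle\in(t)$, while
$\langle\tilde e_0,\Phi e_0\rangle$ is a unit, and
$c_jy_j\in t\cdot(a_1,x)$ for $j\ge2$. Solving for $y_1$ gives (3).
\end{proof}

At a point of $\spec A$ where $x\ne0$, the fibre $X$ is smooth, and
$e_1,\dots,e_h,Fe_h$ is a basis of $H^1(X,\co)$. So $X$ has $p$-rank
zero if and only if $F(Fe_h)=0$. With $a_0=0$, this condition reads
\begin{equation}\label{eqs}
a_h^px+x^pu=0,\qquad a_{i-1}^p+a_h^pa_i+x^py_i=0\quad(1\le i\le h).
\end{equation}
When it holds, $X$ is regular nilpotent with generator $e_1$, and
\begin{equation}\label{forms}
\omega_i^X=\omega_i-\frac{a_i}{x}\,\omega_0\qquad(1\le i\le h).
\end{equation}
Put $\gamma_i=\langle\Phi e_i,\tilde e_1\rangle\in A$, and note that
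$\gamma_h$ is a unit. Pairing $\Phi(Fe_h)$ with $\tilde e_1$ gives
\begin{equation}\label{hasse}
\pm\eta(X,e_1)=\gamma_0x^p+\gamma_1a_1^p+\dots+\gamma_ha_h^p.
\end{equation}

\subsubsection{The Branches}

\begin{proposition}\label{branches}
Suppose that $\omega_1^{C'}$ does not vanish at $P$. Then $V$ is
irreducible in each of the following cases:
\begin{enumerate}
\item $g$ is odd;
\item $g$ is even, and for no prime $q$ dividing $p+1$ is
$\eta(C',e_1)$ a $q$th power in $K$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{coords}(2), $\xi$ and $\zeta_1$ are units. Let
$\theta\in A/I$ be the class of $\xi^p\zeta_1$. By the same formulas,
the residue of $\theta$ in $K$ is $\eta(C',e_1)^{-1}$ times a $(p+1)$st
power. Let $L$ be the fraction field of $A/I$.

Every component of $V$ has dimension $2h-1$. It meets $\{t=0\}$ inside
$\spec A/I$, which is irreducible of dimension $2h-2$, so it contains
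$\spec A/I$. By faithful flatness we may therefore replace $A$ by the
completion $L[[a_1,\dots,a_h,u,t]]$ of $A_I$. Then $V$ becomes a curve,
finite over $L[[t]]$. Let $\Sigma$ be the set of solutions
$(a_1,\dots,a_h,u)$ of \eqref{eqs} in an algebraic closure of $L((t))$,
with all coordinates of positive valuation. We must show that the
Galois group acts transitively on $\Sigma$.

Normalize the valuation by $v(t)=N:=1+p+\dots+p^h$. Take a solution and
put $\nu_i=v(a_i)$. The equation with $i=1$ shows that $a_1a_h\ne0$ and
$p\nu_h+\nu_1=(p+1)N$. The equations with $i\ge2$ can then be written
\[
a_i=-(a_{i-1}/a_h)^p+a_1\zeta_i/\zeta_1.
\]
If $p(\nu_1-\nu_h)\ge\nu_1$, induction gives $\nu_i\ge\nu_1$ for all
$i$. Then $\nu_1\le p(\nu_1-\nu_h)\le0$, which is absurd. So
$p(\nu_1-\nu_h)<\nu_1$, and induction now gives
$\nu_i=p(\nu_{i-1}-\nu_h)<\nu_{i-1}$ for $2\le i\le h$. These linear
relations and the first equation of \eqref{eqs} force
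\[
\nu_i=(p+1)(p^{i-1}+\dots+p^{h-1}),\qquad v(u)=p^h+1.
\]

Write $t=\varpi^N$, $a_i=\varpi^{\nu_i}\alpha_i$ and
$u=\varpi^{p^h+1}\mu$. In terms of the units $\alpha_i$ and $\mu$, the
system \eqref{eqs} becomes
\begin{gather*}
\mu=-\alpha_h^p\,\xi^{1-p},\qquad
\alpha_1=-\alpha_h^{-p}\xi^p\zeta_1,\\
\alpha_i=-\alpha_h^{-p}\alpha_{i-1}^p
+\varpi^{\nu_1-\nu_i}\alpha_1\zeta_i/\zeta_1\quad(i\ge2).
\end{gather*}
Modulo $\varpi$, the series $\xi$ and $\zeta_i$ are constants in $L$,
and the right sides involve only $p$th powers of the unknowns. Thus the
Jacobian matrix of the system is the identity modulo $\varpi$. By
Hensel's lemma, every solution of the reduced system lifts uniquely.

A solution of the reduced system is determined by $\alpha_h$, subject
only to $\alpha_h^N=(-1)^h\theta^{p^{h-1}}$. Consequently $\Sigma$ is
in Galois-equivariant bijection with the set of roots $\rho$ of
\begin{equation}\label{kummer}
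\rho^N=(-1)^h\,(t^{p+1}\theta)^{p^{h-1}}.
\end{equation}
A solution corresponds to the unique root with $v(a_h/\rho-1)>0$.

The integer $N$ is prime to $p$. By Kummer theory, the action on the
roots is transitive unless $t^{p+1}\theta$ is a $q$th power in $L((t))$
for some prime $q\mid N$. That requires $q\mid p+1$, which is
impossible for $g$ odd because then $N\equiv1\pmod{p+1}$. It also
requires $\theta$ to be a $q$th power in $L$. As $A/I$ is normal, the
residue of $\theta$ would then be a $q$th power in $K$, and this is
excluded in case (2).
\end{proof}

\subsection{Ramification of the Hasse Invariant}\label{ram}

To verify the hypothesis in Proposition~\ref{branches}(2), we need
curves with a suitable point at which to attach a tail.

\begin{defn}
Let $X$ be regular nilpotent of genus at least two. A \emph{good zero}
is a point at which $\omega_2^X$ does not vanish and $\omega_1^X$
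vanishes to order one. When $p=2$ we also allow order two.
\end{defn}

The line spanned by $\omega_1^X$ and the plane spanned by
$\omega_1^X,\omega_2^X$ are the annihilators of the images of $F$ and
$F^2$. So the definition does not depend on the generator.

\begin{lemma}\label{good}
In every genus $g\ge2$ there is a regular nilpotent curve with a good
zero, over some algebraically closed extension of $k$.
\end{lemma}

\begin{proof}
We use induction on $g=h+1$. Take $K$ algebraically closed. Let $C'$ be
a supersingular elliptic curve if $h=1$, and a curve with a good zero
$Q$ if $h\ge2$. Choose $P$ with $\omega_1^{C'}(P)\ne0$, so that $\xi$
and $\zeta_1$ are units. Since $V\not\subset\{t=0\}$, there is a local
homomorphism $A\to K[[\varpi]]$ whose generic point maps into
$V\setminus\{t=0\}$. The geometric generic fibre $X$ is regular
nilpotent.

Suppose that $h\ge2$. Near $Q$ the form $\omega_0$ is divisible by $t$,
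hence by $x$. By \eqref{forms}, $\omega_1^X$ and $\omega_2^X$ extend
over a neighborhood of $Q$ and reduce there to $\omega_1^{C'}$ and
$\omega_2^{C'}$. By Weierstrass preparation, $\omega_1^X$ has a zero
specializing to $Q$, and it is a good zero.

Suppose that $h=1$. The canonical system of $X$ has degree two and no
base points. So we need only show that, for odd $p$, the form
$\omega_1^X$ has two distinct zeros. By \eqref{eqs} we have
$a_1^{p+1}=-x^py_1$, so $a_1/x$ is a unit. By \eqref{node} and
\eqref{forms}, near the node
\[
\omega_1^X=(\lambda_1w_1+\lambda_2w_2+\lambda_0t)\,dw_1/w_1
\]
with $\lambda_1,\lambda_2$ units. Substitute $w_1=z\sqrt t$ and
$w_2=\sqrt t/z$, and divide the coefficient by $\sqrt t$. It reduces to
$\bar\lambda_1z+\bar\lambda_2/z$ with $\bar\lambda_i\in K^\times$. This
has two simple roots, and they lift by Hensel's lemma.
\end{proof}

\begin{proposition}\label{arc}
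Let $g\ge3$ and let $q\ne p$ be a prime. There exist a strictly
Henselian local domain $B\supset k$ and a smooth curve of genus $g$
over $B$ with the following property. Its generic fibre $X$ is regular
nilpotent, and has a generator $e$ for which $\eta(X,e)$ is not a $q$th
power in the fraction field of $B$.
\end{proposition}

\begin{proof}
We use the notation of Section~\ref{tail}, with $K$ algebraically
closed, $h=g-1\ge2$, and $P$ a good zero of $C'$ of order $\delta$.
Thus $\delta=1$, or $\delta=p=2$. By Lemma~\ref{coords}(2), $\zeta_2$
is a unit.

Moving $P$ on the fixed curve $C'$ gives a smooth formal curve in
$\spec A/I$, with a parameter $s$. By Lemma~\ref{coords}(1), $A$ has a
quotient $A_1=K[[a_1,\dots,a_h,u,t,s]]$ in which $I$ cuts out this
curve. By Lemma~\ref{coords}(2), $\xi$ vanishes to order $\delta$ on
it. Hence $A_1/(a_1,\dots,a_h,u,\xi)$ is free of rank $\delta$ over
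$K[[t]]$.

Let $R$ be the localization of $A_1$ at a minimal prime of
$(a_1,\dots,a_h,u,\xi)$. It is regular of dimension $h+2$, and $t$ is a
unit in it. The ring $\bar R=R/(a_1,\dots,a_h,u,x)$ has length at most
$\delta$. The residue field of $R$ is finite over $K((t))$, and we give
it the valuation with $v(t)=1$. Elements of $A$ have $v\ge0$, so
$v(y_2)=1$ and $v(y_i)\ge1$ for all $i$.

With $b,b_0,b_1$ as in Lemma~\ref{coords}(3), let $R'$ be the quotient
of $R[\alpha_1,\dots,\alpha_h]$ by the $2h+1$ relations
\begin{gather*}
a_i=x\alpha_i\quad(1\le i\le h),\qquad u=-x\alpha_h^p,\\
\alpha_{i-1}^p+x\alpha_h^p\alpha_i+y_i=0\quad(2\le i\le h),\\
\alpha_h^p(\alpha_1-tb_0)+b+tb_1\alpha_1=0.
\end{gather*}
All the equations \eqref{eqs} hold in $R'$. For the one with $i=1$,
multiply the last relation by $x^{p+1}$ and use Lemma~\ref{coords}(3).

The ring $R'/(x)$ is obtained from $\bar R$ in two steps. First we
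adjoin $\alpha_1,\dots,\alpha_{h-1}$ with $\alpha_{i-1}^p=-y_i$. The
result is a local ring, and in its residue field $v(\alpha_1)=1/p$.
Hence $\alpha_1-tb_0$ is a unit. Then we adjoin a $p$th root $\alpha_h$
of $-(b+tb_1\alpha_1)/(\alpha_1-tb_0)$. So $R'/(x)$ is an Artin local
ring, free of rank $p^h$ over $\bar R$. Its length divides
$p^h\operatorname{length}(\bar R)$, and is therefore \emph{a power of
$p$}. In its residue field we have
\begin{equation}\label{vals}
v(\alpha_i)>0\quad(i<h),\qquad v(\alpha_h^p)=-1/p.
\end{equation}

Let $R''$ be the strict Henselization of $R'$ at the unique point where
$x=0$. The local ring of $R[\alpha_1,\dots,\alpha_h]$ at that point is
regular of dimension $2h+2$. The $2h+1$ relations together with $x$
form a system of parameters in it, hence a regular sequence. Thus $R''$
has dimension one and $x$ is not a zero divisor.

The right side of \eqref{hasse} is the element
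\[
\eta=x^p(\gamma_0+\gamma_1\alpha_1^p+\dots+\gamma_h\alpha_h^p)
\]
of $R''$. By \eqref{vals}, the residue of the factor in parentheses has
valuation $-1/p$, so that factor is a unit of $R''$. It follows that
the length of $R''/(\eta)$ is a power of $p$. On the other hand, by
\cite[Lemma A.2.7 and \S A.3]{fulton},
\[
\operatorname{length}R''/(\eta)=\sum_{\mathfrak p}
\operatorname{length}(R''_{\mathfrak p})\cdot
\operatorname{ord}_{R''/\mathfrak p}(\eta),
\]
where $\mathfrak p$ runs over the minimal primes. Each
$\operatorname{ord}_{R''/\mathfrak p}$ is a homomorphism from the
multiplicative group of the fraction field to $\mathbb Z$.

For some $\mathfrak p$ the order of $\eta$ must be prime to $q$. Take
$B=R''/\mathfrak p$. The pullback of $C$ to $B$ is smooth because $t$
is a unit. Since $x\ne0$ in $B$ and \eqref{eqs} holds, the generic
fibre is regular nilpotent with Hasse invariant $\pm\eta$, and this is
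not a $q$th power.
\end{proof}

\section{Geometry of the Strata of Spin Curves}\label{geometry}

\subsection{Basic Properties of Covers}

\begin{defn}
A \emph{cover} of $\Mct_{g,n}$ is a representable, finite \'etale
morphism $Y\to\Mct_{g,n}$ of stacks over $W$.
\end{defn}

The complement of $\Mct_{g,n}$ in the smooth, proper stack
$\Mbar_{g,n}$ is a relative normal crossings divisor, and its generic
points have characteristic zero. So covers are tame, and Abhyankar's
lemma and the specialization theorem give the following (see
\cite[Expos\'es X and XIII]{sga} and \cite[\S5]{dm}).

\begin{fact}\label{tame}
For any cover $Y$, the connected components of $Y$, of $Y_k$ and of
$Y_{\mathbb C}$ correspond bijectively. The same is true for finite
\'etale covers of a smooth, proper curve over $W$. In the monodromy
action of the mapping class group on a fibre of $Y_{\mathbb C}$, Dehn
twists on separating curves act trivially, and all Dehn twists act with
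order prime to $p$.
\end{fact}

In low genus we also need the next two facts.

\begin{fact}\label{groups}\ 
\begin{enumerate}
\item The Torelli group of a closed surface of genus two is generated
by separating twists. In genus three it is generated by separating
twists and the conjugates of any one bounding pair map \cite{powell},
and it is abelian modulo the separating twists \cite{johnson}.
\item For $g\ge2$, the $\ell$th powers of transvections generate the
kernel of $Sp_{2g}(\mathbb Z)\to Sp_{2g}(\mathbb Z/\ell)$
\cite{mennicke}. The group $Sp_6(\mathbb Z)$ is perfect.
\end{enumerate}
\end{fact}

\begin{fact}[\cite{chai,chai-oort}]\label{abelian}
Let $\ell\ge3$ be an integer prime to $p$, and let
$\mathcal A_{g,\ell}$ be the moduli of principally polarized abelian
varieties over $k$ with symplectic level-$\ell$ structure. If $(g,f)$
is not $(1,0)$ or $(2,0)$, the locus of $p$-rank $f$ in
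$\mathcal A_{g,\ell}$ is irreducible of dimension $g(g-1)/2+f$.
\end{fact}

\subsection{Relations Between Covers}\label{relations}

We use three constructions.
\begin{enumerate}
\item \emph{Roots.} Let $\ck$ be a line bundle, of degree divisible by
$r$, on the universal stable curve over $\mathbb Z[1/r]$. The stack
$\SK$ of smooth curves with an $r$th root of $\ck$ is a $\mu_r$-gerbe
over a finite \'etale cover of $\mathfrak M_{g,n}$. The normalization
of $\Mct_{g,n}$ in the latter is a cover in our sense. Indeed, dual
graphs are trees, so \'etale locally on $\Mct_{g,n}$ we may twist $\ck$
by vertical divisors until its degree on each component of each fibre
is divisible by $r$. The roots of the twisted bundle form a torsor
under the $r$-torsion of the Jacobian, which is finite and \'etale.

\item \emph{Forgetting points.} Let $g\ge2$ and let $Y$ be a cover of
$\Mct_{g,n}$. The morphism $Y\to\Mct_g$ is proper and flat with
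geometrically reduced fibres, so its Stein factorization $Y'$ is a
cover of $\Mct_g$ \cite[X.1.2]{sga}. The morphism $Y\to Y'$ is flat
with geometrically connected fibres, and its fibres over smooth curves
are smooth. By Fact~\ref{pure}(1), the irreducible components of $Y^f$
and of $(Y')^f$ therefore correspond bijectively.

\item \emph{Attaching a tail.} Let $Y$ be a cover of $\Mct_g$, and let
$E$ be an elliptic curve over $k$ with a chosen lift to $W$. Pulling
$Y$ back along $(C',P)\mapsto C'\cup_PE$ gives a cover $Y_E$ of
$\Mct_{g-1,1}$.
\end{enumerate}

\subsection{Irreducibility}

We can now state the main theorem. Let $\SKbar$ be the compactification
of $\SK$ constructed in \cite{jarvis}.

\begin{theorem}\label{main}
Let $p\nmid r$ and $0\le f\le g$, and suppose that $(g,f)$ is not
$(1,0)$ or $(2,0)$. In each connected component of $\SK_k$ or of
$\SKbar_k$, the locus of $p$-rank $f$ is irreducible, of dimension
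$2g-3+n+f$.

In particular, each of $(\Sm)^f$ and $(\Smbar)^f$ is the disjoint union
of $d_{g,r}(\mathbf m)$ irreducible components, and
$\mathfrak M_{g,n}^f$ is irreducible.
\end{theorem}

The morphism $\SKbar\to\Mbar_{g,n}$ is flat, by the description of the
universal deformation in \cite[\S2.4]{jarvis}. So by
Fact~\ref{pure}(1), smooth curves are dense in each stratum of
$\SKbar$, and the dimension is as stated. The number of connected
components of $\Sm$ is $d_{g,r}(\mathbf m)$ by \cite[\S3.3]{jarvis}. In
view of Section~\ref{relations}(1), Theorem~\ref{main} is thus a
consequence of the following.

\begin{theorem}\label{covers}
Let $Y$ be a connected cover of $\Mct_{g,n}$, and let $0\le f\le g$. If
$(g,f)$ is not $(1,0)$ or $(2,0)$, then $Y^f$ is irreducible.
\end{theorem}

The proof occupies the rest of this section. If $f=g$, then $Y^f$ is a
non-empty open substack of the smooth, connected stack $Y_k$. So we
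assume $f<g$, and hence $g\ge2$. By Section~\ref{relations}(2), the
theorem for $n=0$ implies it for all $n$ in the same genus, and we take
$n=0$.

We may replace $Y$ by any connected cover that dominates it. So we may
assume that $Y$ is Galois, with group $G$, and that it dominates the
cover of level-$\ell$ structures. Here $\ell\ge3$ is prime to $p$, and
by Fact~\ref{tame} we can choose it so that the $\ell$th power of every
Dehn twist is trivial in $G$.

\subsubsection{Genus Two and Three}

Let $T\subset G$ be the image of the Torelli group. By
Fact~\ref{groups}(2), $G/T=Sp_{2g}(\mathbb Z/\ell)$, and $Y/T$ is the
level-$\ell$ cover. On smooth curves, the non-empty fibres of
$Y_k/T\to\mathcal A_{g,\ell}$ are the orbits of $\pm1$, by Torelli's
theorem.

For $g=2,3$ we have $2g-3=g(g-1)/2$. So every irreducible component of
$(Y/T)^f$ dominates the irreducible locus of Fact~\ref{abelian}, and
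$\pm1$ permutes these components transitively. If $g=2$, then $-1$ acts
trivially on points, because of the hyperelliptic involution. Also
$T=1$ by Fact~\ref{groups}(1). This proves the theorem in genus two.

Let $g=3$. The perfect group $G/T$ acts transitively on the components
of $(Y/T)^f$, of which there are at most two. So there is only one, and
$T$ acts transitively on the components of $Y^f$. Since $T$ is abelian,
they all have the same stabilizer $T_0\subset T$, and $T_0$ is normal
in $G$. By Fact~\ref{groups}(1), it suffices to find a bounding pair
map in $T_0$.

Choose an elliptic curve $E$ of $p$-rank $\min(f,1)$. Choose a smooth
curve $C'$ of genus two over $k$, with $p$-rank $f-\min(f,1)$ and
$a$-number one. In $p$-rank one the condition on the $a$-number is
automatic. In $p$-rank zero such a curve exists by Lemma~\ref{good},
since the conditions are locally closed.

Pull $Y$ back to $C'$ along $P\mapsto C'\cup_PE$, and let $D$ be a
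connected component of the result. It is an irreducible curve mapping
to $Y^f$. For general $P$, the stratum has a single formal branch at
$C'\cup_PE$. This follows from Lemma~\ref{smooth} if $f>0$, and from
Proposition~\ref{branches}(1) if $f=0$. So the image of $D$ lies in
exactly one component of $Y^f$, and the stabilizer of $D$ in $G$ fixes
that component.

Lift $C'$ and $E$ to $W$. By Fact~\ref{tame}, the stabilizer of $D$ is,
up to conjugacy, the image of the group of mapping classes that push a
handle around the loops of a surface of genus two. This group lies in
the Torelli group, and pushing around a non-separating simple loop
gives a bounding pair map. Hence $T_0=T$, which proves the theorem in
genus three.

\subsubsection{Higher Genus}

Let $g=h+1\ge4$, and assume Theorem~\ref{covers} in genus $h$ for all
$n$ and all $p$-ranks. There are no exceptional cases in genus $h$.

\begin{lemma}\label{spread}
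Let $Z$ be an irreducible component of $Y^f$. Let $E$ be an elliptic
curve of $p$-rank $\epsilon$, and let $D$ be a connected component of
$Y_E$. If some point of $D_k$ maps into $Z$, then all of
$D^{f-\epsilon}$ maps into $Z$.
\end{lemma}

\begin{proof}
The clutching morphism $\mathfrak M_{1,1}\times\Mct_{h,1}\to\Mct_g$ is
\'etale locally the inclusion of a divisor. So preserving the node
imposes at most one condition on $Z$ at the given point. If
$\epsilon=1$, fixing the tail imposes at most one more. If
$\epsilon=0$, it imposes none. Indeed, the $p$-ranks of the two parts
are semicontinuous and their sum is constant on $Z$, so the tail stays
supersingular and cannot vary.

The preimage of $Z$ in $D_k$ is therefore a closed subset of
$D^{f-\epsilon}$ of dimension at least
\[
(2g-3+f)-1-\epsilon=2h-2+(f-\epsilon)=\dim D^{f-\epsilon}.
\]
By induction $D^{f-\epsilon}$ is irreducible, and the lemma follows.
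\end{proof}

From now on put $\epsilon=\min(f,1)$. Fix a curve
$X=E_1\cup C''\cup E_2$ over $k$ with two elliptic tails, where $E_1$
has $p$-rank $\epsilon$, $E_2$ is supersingular, and $C''$ is smooth of
genus $g-2$ and $p$-rank $f-\epsilon$. Let $Y[X]$ be the fibre of $Y$
over $X$.

\begin{lemma}\label{all}
Every irreducible component $Z$ of $Y^f$ contains all of $Y[X]$.
\end{lemma}

\begin{proof}
The image of $Z$ is a component of $(\Mct_g)^f$. By
Fact~\ref{pure}(2), $Z$ has a point over a curve with an elliptic tail
$E$ of $p$-rank $\epsilon$. Every connected component of $Y_E$ maps
onto $\Mct_{h,1}$, so Lemma~\ref{spread} gives a point of $Z$ over
$E\cup C''\cup E_2$. Applying the lemma to the tail $E_2$, we obtain a
point of $Z$ over $X$.

By Lemma~\ref{spread} again, the non-empty set $Z\cap Y[X]$ is
invariant under the monodromy of both $(Y_{E_1})_k$ and $(Y_{E_2})_k$.
Lift $X$ to $W$, preserving its nodes. By Fact~\ref{tame}, we can
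compute the orbits of these monodromy groups over $\mathbb C$. There
the two tails correspond to disjoint one-holed tori in a surface of
genus $g$. The set $Z\cap Y[X]$ is invariant under every mapping class
supported away from one of them.

Take the tori to be the first and last handles. Since $g\ge3$, each of
the Lickorish curves misses one of the two, and the twists on these
curves generate the mapping class group \cite[\S4.4]{farb-margalit}. As
$Y_{\mathbb C}$ is connected, $Z\cap Y[X]=Y[X]$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{covers}]
Fix a connected component $D$ of $Y_{E_1}$. By Lemmas~\ref{all}
and~\ref{spread}, every irreducible component of $Y^f$ contains the
image of $D^{f-\epsilon}$. The latter is irreducible, and its locus of
smooth curves is a scheme, because of the level structure. Let $K$ be
its function field, and let $C_0=C'\cup_PE_1$ be the corresponding
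curve over $K$.

The universal deformation of $C_0$ gives a flat morphism
$\spec A\to Y_k$, whose closed point maps into every component of
$Y^f$. By going down, the generic point of every component lies in the
image of $V$. So it suffices to prove that $V$ is irreducible.

There is a curve of compact type with genus $h$, $p$-rank $f-\epsilon$
and $a$-number one. To obtain it, attach $f-\epsilon$ ordinary elliptic
tails to a regular nilpotent curve of genus $h-f+\epsilon\ge1$; such a
curve exists by Lemma~\ref{good}, or is a supersingular elliptic curve.
Now $(C',P)$ lies over the generic point of the irreducible stratum
$(\Mct_{h,1})^{f-\epsilon}$. So $C'$ has $a$-number one, by
semicontinuity. If $f>0$, then $E_1$ is ordinary and $V$ is irreducible
by Lemma~\ref{smooth}.

Suppose that $f=0$. Then $C'$ is regular nilpotent, and $\omega_1^{C'}$
does not vanish at the generic point $P$. If $g$ is odd,
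Proposition~\ref{branches}(1) applies.

Finally, suppose that $f=0$ and $g$ is even, so that $h\ge3$ is odd.
Let $q$ be a prime dividing $p+1$. Let $U\subset D^0$ be the open
subscheme of regular nilpotent curves. It is smooth by
Lemma~\ref{smooth}, and its function field is $K$. Take the curve of
genus $h$ over $B$ given by Proposition~\ref{arc}. Since $B$ is
strictly Henselian, this curve has a section, and the resulting
morphism $\spec B\to\Mct_{h,1}$ lifts to $D$. The generic point of
$\spec B$ maps to a point $z\in U$.

Choose a generator $e$ over $\co_{U,z}$. Its Hasse invariant $\eta$ is
a unit of that ring. If $\eta$ were a $q$th power in $K$, it would be
one in the normal ring $\co_{U,z}$, and hence in the fraction field of
$B$. This contradicts Proposition~\ref{arc}, because for odd $h$ the
class of the Hasse invariant modulo $q$th powers does not depend on the
generator. So Proposition~\ref{branches}(2) applies and $V$ is
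irreducible. This proves Theorem~\ref{covers}, and with it
Theorem~\ref{main}.
\end{proof}

\begin{nb}
The proof also shows that the general curve in each stratum with $f<g$
has $a$-number one. Moreover, Theorem~\ref{covers} applies to fibre
products of spaces of roots, and to abelian level structures of level
prime to $p$.
\end{nb}

\begin{nb}\label{sharp}
The two excluded cases fail already for $r=1$. There is more than one
supersingular elliptic curve when $p=11$ or $p\ge17$, and the
supersingular locus in genus two is reducible for $p\ge13$
\cite{katsura-oort}. Thus Theorem~\ref{main} covers every pair $(g,f)$
for which Jarvis's count can hold in all characteristics prime to $r$.
\end{nb}

\begin{thebibliography}{99}

\bibitem{ap} J.~D. Achter and R. Pries, \emph{Monodromy of the $p$-rank
strata of the moduli space of curves}, Int. Math. Res. Not. (2008),
rnn053; arXiv:0707.2110.

\bibitem{chai} C.-L. Chai, \emph{Monodromy of Hecke-invariant
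subvarieties}, Pure Appl. Math. Q. \textbf{1} (2005), 291--303.

\bibitem{chai-oort} C.-L. Chai and F. Oort, \emph{Monodromy and
irreducibility of leaves}, Ann. of Math. \textbf{173} (2011),
1359--1396.

\bibitem{dm} P. Deligne and D. Mumford, \emph{The irreducibility of the
space of curves of given genus}, Publ. Math. IH\'ES \textbf{36} (1969),
75--109.

\bibitem{ekedahl} T. Ekedahl, \emph{The action of monodromy on torsion
points of Jacobians}, Arithmetic algebraic geometry, Progr. Math.
\textbf{89}, Birkh\"auser, 1991, 41--49.

\bibitem{evdg} T. Ekedahl and G. van der Geer, \emph{Cycle classes of
the E-O stratification on the moduli of abelian varieties}, Algebra,
arithmetic, and geometry I, Progr. Math. \textbf{269}, Birkh\"auser,
2009, 567--636.

\bibitem{fvdg} C. Faber and G. van der Geer, \emph{Complete
subvarieties of moduli spaces and the Prym map}, J. Reine Angew. Math.
\textbf{573} (2004), 117--137.

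\bibitem{farb-margalit} B. Farb and D. Margalit, \emph{A primer on
mapping class groups}, Princeton Univ. Press, 2012.

\bibitem{fay} J. Fay, \emph{Theta functions on Riemann surfaces},
Lecture Notes in Math. \textbf{352}, Springer, 1973.

\bibitem{fulton} W. Fulton, \emph{Intersection theory}, second ed.,
Springer, 1998.

\bibitem{sga} A. Grothendieck, \emph{Rev\^etements \'etales et groupe
fondamental (SGA 1)}, Lecture Notes in Math. \textbf{224}, Springer,
1971.

\bibitem{jarvis} T.~J. Jarvis, \emph{Geometry of the moduli of higher
spin curves}, Internat. J. Math. \textbf{11} (2000), 637--663;
arXiv:math/9809138.

\bibitem{johnson} D. Johnson, \emph{The structure of the Torelli group
II}, Topology \textbf{24} (1985), 113--126.

\bibitem{katsura-oort} T. Katsura and F. Oort, \emph{Families of
supersingular abelian surfaces}, Compositio Math. \textbf{62} (1987),
107--167.

\bibitem{katz} N. Katz, \emph{Algebraic solutions of differential
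equations ($p$-curvature and the Hodge filtration)}, Invent. Math.
\textbf{18} (1972), 1--118.

\bibitem{koblitz} N. Koblitz, \emph{$p$-adic variation of the
zeta-function over families of varieties defined over finite fields},
Compositio Math. \textbf{31} (1975), 119--218.

\bibitem{mennicke} J. Mennicke, \emph{Zur Theorie der Siegelschen
Modulgruppe}, Math. Ann. \textbf{159} (1965), 115--129.

\bibitem{oort} F. Oort, \emph{A stratification of a moduli space of
abelian varieties}, Moduli of abelian varieties, Progr. Math.
\textbf{195}, Birkh\"auser, 2001, 345--416.

\bibitem{oort-steenbrink} F. Oort and J. Steenbrink, \emph{The local
Torelli problem for algebraic curves}, Journ\'ees de g\'eom\'etrie
alg\'ebrique d'Angers, Sijthoff \& Noordhoff, 1980, 157--204.

\bibitem{powell} J. Powell, \emph{Two theorems on the mapping class
group of a surface}, Proc. Amer. Math. Soc. \textbf{68} (1978),
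347--350.

\end{thebibliography}

\end{document}
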